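\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\def\RR{\mathbb{R}}
\def\pa{\partial}
\def\na{\nabla}
\def\eps{\varepsilon}
\def\bO{\bar{\Omega}}
\def\dO{\pa\Omega}
\def\dd{\,{\rm d}}
\def\jv{\langle v\rangle}
\def\cS{\mathcal{S}}
\def\cV{\mathcal{V}}
\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\cB{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}{Definition}[section]
\newtheorem{rmq}[thm]{Remark}

\title{Smoothness and optimal boundary regularity\\ for the Boltzmann equation in convex domains}
\author{Claude}
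\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regularity of the hard sphere Boltzmann equation in a smooth, strongly convex domain of $\RR^3$, with specular, diffuse or Maxwell reflection at the wall. We prove that every solution with a Gaussian upper bound and a smooth compatible initial datum is $C^\infty$ inside the domain, and has bounded conormal derivatives of all orders up to the grazing set. No smallness is assumed. To our knowledge, earlier results stopped short of two derivatives. For specular reflection we also find the optimal regularity up to the wall: solutions are Lipschitz continuous on the closed phase space, and in every such domain there are smooth compactly supported data for which they are not $C^1$. In a ball, we determine the critical Sobolev exponent in velocity for the free transport problem that arises in anomalous diffusion limits, which answers a question of Cesbron.
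\end{abstract}

\tableofcontents

\section{Introduction}

A particle that travels almost parallel to the wall of a convex vessel hits it many times in a short interval, and the derivatives of its trajectory blow up as its angle with the wall goes to zero. This loss of regularity is a recurrent obstacle in the analysis of confined kinetic equations. In \cite{Cesbron}, for instance, Cesbron derives a fractional diffusion equation from a kinetic model with specular reflection by composing test functions with the billiard flow. He controls two velocity derivatives of these compositions in a ball, explains that the lack of such bounds keeps his proof from covering other strongly convex domains, and points out that the optimal regularity of free transport is open even in the ball.

Our purpose is to find out how much regularity survives the reflections. We answer the question of \cite{Cesbron} along the way, but our main concern is its nonlinear form. Collisions exchange grazing velocities with all the others, so one may fear that they carry the singularity into the whole domain. We show that they do not. We consider the Boltzmann equation
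\begin{subequations}\label{eq:B}
\begin{align}
&\pa_tF+v\cdot\na_xF=Q(F,F) &&\text{in }[0,T]\times\Omega\times\RR^3,\\
&F(0,x,v)=F_{in}(x,v) &&\text{in }\Omega\times\RR^3,
\end{align}
\end{subequations}
for hard spheres. The domain $\Omega\subset\RR^3$ is bounded, of class $C^\infty$ and \emph{strongly convex}: it is convex and the second fundamental form of $\dO$ is positive definite. Let $n(x)$ be the \emph{inward} unit normal. We split $\dO\times\RR^3$ into the incoming, outgoing and grazing sets
\[
\Sigma_-=\{v\cdot n>0\},\qquad \Sigma_+=\{v\cdot n<0\},\qquad \Sigma_0=\{v\cdot n=0\}.
\]
On $\Sigma_-$ we impose Maxwell's condition with a constant accommodation coefficient $\iota\in[0,1]$:
\begin{equation}\label{eq:BC}
F(t,x,v)=(1-\iota)F(t,x,\cR_xv)+\iota M(x,v)\,j[F](t,x),\qquad j[F]=\int_{u\cdot n<0}F(t,x,u)|u\cdot n|\dd u.
\end{equation}
Here $\cR_xv=v-2(v\cdot n)n$, and $M=(2\pi\theta^2)^{-1}e^{-|v|^2/2\theta}$ for a smooth wall temperature $\theta(x)>0$. The two extreme cases are:
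\begin{itemize}
\item \emph{specular reflection}, $\iota=0$, where the particles follow billiard trajectories between collisions;
\item \emph{diffuse reflection}, $\iota=1$, where the wall erases the memory of the velocity.
\end{itemize}

The theory of bounded solutions near a Maxwellian goes back to Guo \cite{Guo}, who proved in 2010 that they are continuous away from $\Sigma_0$ in strongly convex domains. His existence results were extended by Kim and Lee \cite{KimLee} for specular reflection and by Briant and Guo \cite{BriantGuo} for Maxwell's condition. Convexity matters: Kim \cite{Kim} showed that with diffuse reflection, discontinuities form at concave parts of the wall and travel into the domain.

Derivatives were first estimated by Guo, Kim, Tonon and Trescases \cite{GKTT}. They construct $C^1$ solutions away from $\Sigma_0$, with bounds that blow up like negative powers of a kinetic distance to $\Sigma_0$, and they give examples whose second derivatives do not exist up to the boundary. For stationary problems with diffuse reflection, Chen, Hsia and Kawagoe \cite{CHK} bounded the first derivatives in the linearized case, and Chen and Kim \cite{ChenKim} reached $C^{1,\beta}$, $\beta<1$, away from the grazing set in the nonlinear case. Ko and Lee \cite{KoLee} studied the conditions on the data under which free transport in a disk is $C^2$ away from $\Sigma_0$. We know of no earlier result that gives two derivatives for \eqref{eq:B} inside a general strongly convex domain, nor of one that gives an unweighted gradient bound up to $\Sigma_0$.

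For kinetic Fokker--Planck equations, the boundary regularity has recently been determined by Ros-Oton and Weidner \cite{RW} for specular reflection and by Kim and Weidner \cite{KW} for Maxwell's condition. In that setting hypoellipticity gives interior smoothness from the start. Equation \eqref{eq:B} has no such smoothing effect, and interior smoothness has to be propagated through every encounter with the wall.

\subsection{Preliminaries on the collision operator and the domain}

We write $Q(f,g)=Q_+(f,g)-\nu[g]f$, where $\nu[g](v)=2\pi\int|v-u|g(u)\dd u$ and, in Carleman's representation \cite{Carleman},
\begin{equation}\label{eq:Carleman}
Q_+(f,g)(v)=\int_{\RR^3\times\mathbb S^2}|(v-v_*)\cdot\omega|f(v')g(v'_*)\dd v_*\dd\omega
=2\iint\delta(p\cdot q)f(v+p)g(v+q)\dd p\dd q.
\end{equation}
The velocities are related by $v'=v+p$, $v'_*=v+q$ and $v_*=v+p+q$, so that
\begin{equation}\label{eq:energy}
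|v'|^2+|v'_*|^2=|v|^2+|v_*|^2.
\end{equation}
The operator $Q_+$ is symmetric in $f$ and $g$. Both $Q_+$ and $\nu$ commute with translations and orthogonal maps of the velocity, and with dilations up to a constant factor.

Fix $y\in C^\infty(\bO)$, positive in $\Omega$ and equal to the distance to $\dO$ near $\dO$. We set
\[
n=\na y,\qquad w=v\cdot n,\qquad v_\tau=v-wn,\qquad a_i=e_i-n_in,\qquad \varrho(v)=\frac{|v|^2}{\jv},
\]
with $\jv=(1+|v|^2)^{1/2}$. On $\dO$ the matrix $K=-\na^2y$ is positive definite on the tangent plane. We measure regularity with the \emph{horizontal} vector fields
\begin{equation}\label{eq:hor}
\pa_t,\qquad y\,\pa_{x_i},\qquad H_i=a_i\cdot\na_x+\big(w\,\pa_in-(v\cdot\pa_in)\,n\big)\cdot\na_v
\end{equation}
and the \emph{vertical} vector fields
\begin{equation}\label{eq:ver}
w\,n\cdot\na_v,\qquad (v_\tau)_i\,a_j\cdot\na_v,\qquad \varrho\,a_j\cdot\na_v,\qquad y\,v_i\pa_{v_j}.
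\end{equation}
The field $H_i$ moves $x$ along the wall and rotates $v$ with the normal. We call \eqref{eq:hor}--\eqref{eq:ver} the \emph{generators}, and we write $Y^I$ for a product of $|I|$ of them. They span all directions at the points of $[0,T]\times\Omega\times(\RR^3\setminus0)$, and all directions tangent to the boundary at the points of $[0,T]\times\Sigma_\pm$.

\subsection{Main Results}

We fix $0<\vartheta_0\le1/(2\max\theta)$. The upper bound plays no role when $\iota=0$.

\begin{defi}
A \emph{bounded solution} of \eqref{eq:B}--\eqref{eq:BC} is a measurable function $F$ which, together with its traces, satisfies $|F|\le Ce^{-\vartheta_0|v|^2}$, solves \eqref{eq:B} in integral form along almost every segment of free flight, and satisfies \eqref{eq:BC} almost everywhere.
\end{defi}

As in any hyperbolic boundary value problem, a mismatch between the datum and the boundary condition at $t=0$ would travel into the domain. We exclude it in the usual way.

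\begin{defi}
A datum $F_{in}\in C^\infty(\bO\times\RR^3)$ is \emph{compatible} if each of its derivatives is $O(e^{-\vartheta_0|v|^2})$ and if all the formal time derivatives
\begin{equation}\label{eq:Fj}
F_0=F_{in},\qquad F_{k+1}=-v\cdot\na_xF_k+\sum_{i=0}^k\binom ki Q(F_i,F_{k-i})
\end{equation}
satisfy \eqref{eq:BC}.
\end{defi}

The second requirement holds if, for $x$ near $\dO$, the datum vanishes or equals a constant Maxwellian that satisfies \eqref{eq:BC}. Our first result is the following.

\begin{thm}\label{thm:smooth}
Let $\iota\in[0,1]$, and let $F$ be a bounded solution on $[0,T]$ with a compatible datum. After modification on a null set,
\[
F\in C^\infty([0,T]\times\Omega\times\RR^3).
\]
Moreover, for every $I$ and every $0<\vartheta<\vartheta_0$,
\begin{equation}\label{eq:conormal}
|Y^IF(t,x,v)|\le C_{I,\vartheta}\,e^{-\vartheta|v|^2}
\end{equation}
in $[0,T]\times\Omega\times\RR^3$ and on $[0,T]\times\Sigma_\pm$.
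\end{thm}

Thus a solution stays smooth as long as it keeps a Gaussian bound. Let for instance $F_{eq}=e^{-|v|^2/2}$, and let $F_{in}\geq0$ have the same conserved quantities as $F_{eq}$, with $\jv^\beta F_{eq}^{-1/2}(F_{in}-F_{eq})$ small in $L^\infty$ for a large $\beta$. A global solution with $|F|\le Ce^{-|v|^2/4}$ exists by \cite{Guo} if $\iota=1$ and $\theta=1$, and by \cite{KimLee} if $\iota=0$. If the datum is compatible, Theorem \ref{thm:smooth} shows that this solution is $C^\infty$ inside $\Omega$ for all times.

Estimates on conormal derivatives are a classical tool for characteristic boundary value problems, see Gu\`es \cite{Gues} and Masmoudi and Rousset \cite{MR}. Two difficulties arise here. First, the commutator of $v\cdot\na_x$ with a tangential derivative contains a normal derivative, because the curvature varies. In Section \ref{sec:transport} we remove it by stretching the distance to the wall at a rate dictated by the curvature. The underlying picture, in which a grazing particle bounces like a ball under gravity, is that of Melrose's normal form \cite{Melrose} and of the kinetic distance of \cite{Guo,GKTT}. Secondly, $Q_+$ is nonlocal in $v$ and makes the singularity on the plane $\{w=0\}$ interact with the one at $v=0$. The weights in \eqref{eq:ver} are chosen so that the same class is preserved by transport and by $Q$, as we show in Section \ref{sec:collision}. Theorem \ref{thm:smooth} is proved in Section \ref{sec:maxwell}.

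In Section \ref{sec:specular} we turn to specular reflection and find the exact regularity up to the wall.

\begin{thm}\label{thm:lip}
Let $\iota=0$.
\begin{enumerate}
\item[(i)] The solution of Theorem \ref{thm:smooth} satisfies $|\na_{t,x,v}F|\le Ce^{-c|v|^2}$ for some $c>0$. In particular it is Lipschitz continuous on $[0,T]\times\bO\times\RR^3$.
\item[(ii)] For every strongly convex $\Omega$ and every $T>0$ there is $0\le f_{in}\in C^\infty_c(\Omega\times\RR^3)$ such that, for all small $\eps>0$, the datum $\eps f_{in}$ has a bounded solution which does not belong to $C^1([0,T]\times\bO\times\RR^3)$.
\end{enumerate}
\end{thm}

So for compatible data the singular weights in the specular estimates of \cite{GKTT} can be removed, and the obstruction to $C^1$ regularity that we find comes from particles at rest on the wall.

\begin{rmq}\label{rmq:uniform}
The proofs of Theorem \ref{thm:smooth} and Theorem \ref{thm:lip}(i) apply without change when $Q$ is replaced by $\eps Q$. For a given datum and a given Gaussian bound, the constants are uniform in $\eps\in[0,1]$, and free transport is the case $\eps=0$. We claim no uniformity for large times or for small mean free paths.
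\end{rmq}

Finally, we return to the problem of \cite{Cesbron}. Let $\eta(x,v)$ be the end point of the billiard trajectory of length $|v|$ that leaves $x$ in the direction of $v$, so that $\psi(\eta(x,-tv))$ solves the free transport equation with datum $\psi(x)$. Such a datum is in general compatible to finite order only. It is shown in \cite{Cesbron} that in a ball, under a Neumann condition on $\psi$, the second velocity derivatives of $\psi\circ\eta$ are locally in $L^p$ for $p<3$. In Appendix \ref{app:ball} we find the critical exponent.

\begin{prop}\label{prop:ball}
Let $\Omega$ be the unit ball of $\RR^d$, $d\ge2$, and let $\psi\in C^\infty(\bO)$ have zero normal derivative on $\dO$. Let $O=\{R_1<|v|<R_2\}$ with $0<R_1<R_2<\infty$, and let $1<p\le\infty$. Then
\[
\psi\circ\eta\in L^p\big(\Omega;W^{\sigma,p}(O)\big)\qquad\text{for all }0\le\sigma<\sigma_p:=\frac32+\frac3{2p}.
\]
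Unless $\psi$ is constant on $\dO$, this fails for every $\sigma>\sigma_p$.
\end{prop}

\section{A priori estimates for the transport equation}\label{sec:transport}

We use the notation
\[
X=v\cdot\na_x,\qquad \cL=\pa_t+X,\qquad P=n\cdot\na_x,\qquad P'=n\cdot\na_v.
\]
Note that $Xy=w$. Near $\dO$ we have $|n|=1$ and $(n\cdot\na)n=0$, hence $Py=P'w=1$ and $Pw=P'y=0$.

\subsection{Conormal vector fields}

Let $\cS_0$ be the algebra of smooth functions $\varphi$ on $\bO\times(\RR^3\setminus0)$ such that $|\na_x^k\na_v^l\varphi|\le C_{k,l}|v|^{-l}$ for all $k,l$. Let $\cV_0$ be the $\cS_0$-module spanned by the generators other than $\pa_t$, and set
\[
\cI=w\,\cS_0+y|v|\,\cS_0,\qquad \cJ=\sum_i(v_\tau)_i\,\cS_0+\varrho\,\cS_0+y|v|\,\cS_0.
\]

\begin{lemma}\label{lem:criterion}
A field $Z=a\cdot\na_x+|v|\,b\cdot\na_v$ with $a,b\in\cS_0^3$ belongs to $\cV_0$ if and only if, near $\dO$,
\begin{equation}\label{eq:criterion}
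Zy\in y\,\cS_0,\qquad Zw\in\cI,\qquad Zv_\tau\in\cJ^3.
\end{equation}
If moreover $a=0$, it is a combination of vertical generators. The module $\cV_0$ is closed under commutators.
\end{lemma}

\begin{proof}
Near $\dO$ we have $H_iy=H_iw=0$ and $H_iv_\tau=-(v_\tau\cdot\pa_in)n$. The other generators clearly satisfy \eqref{eq:criterion}. Conversely, assume \eqref{eq:criterion}. Away from $\dO$ the fields $y\pa_{x_i}$ and $yv_i\pa_{v_j}$ suffice. Near $\dO$ we have $a\cdot n\in y\cS_0$, so we can subtract a combination of the $H_i$ and $y\pa_{x_i}$ to make $a=0$. Then $Z=(Zw)P'+\sum_j(Zv_\tau)_j\,a_j\cdot\na_v$ is a combination of the fields \eqref{eq:ver}. Finally $y\cS_0$, $\cI$ and $\cJ$ are stable under $\cV_0$, so \eqref{eq:criterion} passes to commutators.
\end{proof}

These formulas also show that the generators are tangent to $\dO\times\RR^3$, and that their restrictions commute with the reflection $w\mapsto-w$.

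On $\dO$ we have $-Xw=Kv_\tau\cdot v_\tau$. By strong convexity we can therefore fix $C_0$ so that
\[
\kappa:=-Xw+w^2+C_0\,y|v|^2\approx|v|^2\qquad\text{on }\bO\times\RR^3.
\]
Following \cite{Guo,GKTT}, we measure the distance to the grazing set by
\[
E=w^2+2\kappa y,\qquad \alpha=\frac{\sqrt E}{|v|}\approx\sqrt y+\frac{|w|}{|v|}.
\]
Let $\cS$ be the algebra of smooth functions $\varphi$ on $[0,T]\times\Omega\times(\RR^3\setminus0)$ such that every $Y^I\varphi$ is bounded, and let $\cV$ be the $\cS$-module spanned by $\cV_0$. The set $w^2\cS_0+y|v|^2\cS_0$ contains $E$, is stable under the generators, and consists of functions that are $O(E)$. It also contains $XE/|v|$, because $XE=2w(w^2+C_0y|v|^2)+2yX\kappa$. Hence, for every generator $Y$,
\begin{equation}\label{eq:symbols}
\frac{w}{\sqrt E},\quad \frac{y|v|^2}E,\quad \frac{YE}E,\quad\frac{XE}{|v|E}\ \in\ \cS.
\end{equation}
Since $E=w^2$ is unchanged by reflections, we recover the velocity lemma of \cite{Guo}: along a billiard trajectory of duration $t$, $\alpha$ changes by at most a factor $e^{C|v|t}$. We also let $t_b(x,v)=\sup\{t\ge0:x-tv\in\bO\}$. Taylor's formula for $y$ gives
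\begin{equation}\label{eq:tb}
t_b\ge c\,\frac{|w|}{|v|^2}=c\,\frac{\alpha}{|v|}\qquad\text{on }\Sigma_+.
\end{equation}

We split $X=X_n+X'$ and introduce a dilation $D$ of the normal variables:
\[
X_n=wP-\kappa P',\qquad X'=v_\tau\cdot\na_x+\kappa P',\qquad D=2yP+wP'.
\]
Near $\dO$ we have $X'y=0$ and $X'w=w^2+C_0y|v|^2$, and $X'v_\tau=(v_\tau\cdot\na_x)v_\tau\in|v|\cJ^3$. Lemma \ref{lem:criterion} thus gives $X'\in|v|\cV_0$ and $D\in\cV_0$. We will often use the algebraic identities
\begin{equation}\label{eq:identities}
E\,P=\kappa D+wX_n,\qquad E\,P'=wD-2yX_n.
\end{equation}

\subsection{Commutation with free transport}

\begin{lemma}\label{lem:commute}
The module $\cV$ is spanned over $\cS$ by finitely many fields $Z$, smooth on $(\bO\times(\RR^3\setminus0))\setminus\Sigma_0$, with the following properties. On $\Sigma_\pm$ each $Z$ vanishes or coincides with a generator, and
\begin{equation}\label{eq:good}
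[X,Z]\in\cS\,X+\jv\,\cV.
\end{equation}
\end{lemma}

\begin{proof}
Let $Z\in\cV_0$, and choose $\lambda,\mu,\mu'\in\cS_0$ such that $Zy=\lambda y$ and $Zw=\mu w+\mu'y|v|$ near $\dO$. Consider
\[
W=[X,Z]-(\lambda-\mu)X.
\]
Its $x$-components lie in $|v|\cS_0$ and its $v$-components in $|v|^2\cS_0$. Hence the components of $Wv_\tau$ lie in $|v|^2\cS_0\subset\jv\cJ$. This is the reason for the weight $\varrho$. Next, using $Xy=w$ and $Xw+\kappa\in|v|\cI$, we find near $\dO$
\[
Wy=y\,(X\lambda-\mu'|v|),\qquad Ww\in\omega(Z)\,\kappa+|v|\,\cI,\qquad\text{where }\ \omega(Z):=\lambda-2\mu+\frac{Z\kappa}\kappa\in\cS_0.
\]
By Lemma \ref{lem:criterion}, $Z$ satisfies \eqref{eq:good} as soon as $\omega(Z)\kappa\in|v|\cI$ near $\dO$. This is the case for:
\begin{itemize}
\item the corrected generators $\widetilde Y=Y-\omega(Y)\,yP$, for which $\omega(\widetilde Y)\kappa=-\omega(Y)\,yP\kappa$;
\item the field $D$, for which $\lambda=2$, $\mu=1$ and $\omega(D)\kappa=2yP\kappa+wP'\kappa$;
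\item the field $(1-\chi)yP$, where $\chi(x)$ is a cut-off equal to $1$ near $\dO$.
\end{itemize}
We add one more field, $Z_0=(yw/E)X$. It vanishes on $\Sigma_\pm$, and it satisfies \eqref{eq:good} because, by \eqref{eq:symbols},
\[
[X,Z_0]=\Big(\frac{w^2+yXw}E-\frac{yw|v|}E\,\frac{XE}{|v|E}\Big)X\in\cS\,X.
\]
The first identity in \eqref{eq:identities} reads
\begin{equation}\label{eq:yP}
yP=\frac{\kappa y}E\,D+Z_0-\frac{yw|v|}E\,\frac{X'}{|v|},
\end{equation}
so $Z_0\in\cV$. It remains to see that our fields span $yP$, since they then span every $Y$. Write $X'/|v|$ as a combination of the $\widetilde Y$ plus $\varphi\,yP$, with $\varphi\in\cS_0$. By \eqref{eq:yP}, our fields span $(1+\varphi\,yw|v|/E)\,yP$. As $yw|v|/E=O(\sqrt y)$, they span $\chi\,yP$ if $\chi$ is supported close enough to $\dO$.
\end{proof}

\subsection{The linear problem}

Given a source $S$ and a boundary datum $B$, both zero for $t<0$, let $f=\cT(S,B)$ be the solution of
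\[
\cL f=S\ \text{ for }t\le T,\qquad f=(1-\iota)f\circ\cR+\iota B\ \text{ on }\Sigma_-,\qquad f=0\ \text{ for }t<0.
\]
Follow the billiard trajectory backwards from $(t,x,v)$. Let $t-t_b=t_1>t_2>\dots$ be the times of reflection, and let $N(t')$ be the number of them in $(t',t]$. Then, with $S$ and $B$ evaluated along the trajectory,
\begin{equation}\label{eq:mild}
f(t,x,v)=\int_0^t(1-\iota)^{N(t')}S(t')\dd t'+\sum_{i\ge1}\iota(1-\iota)^{i-1}B(t_i).
\end{equation}
As in \cite{GKTT}, we absorb the growth in $v$ with a weight that depends on time. For $0<\gamma T<\vartheta_1$ and $\Lambda\ge0$ we set
\[
m(t,v)=e^{\Lambda t-(\vartheta_1-\gamma t)\jv^2},\qquad \|f\|_k=\sum_{|I|\le k}\big\|Y^If/m\big\|_{L^\infty}.
\]
The derivatives are taken in the sense of distributions on $(-\infty,T)\times\Omega\times(\RR^3\setminus0)$, or on $(-\infty,T)\times\Sigma_-$ for boundary data. For a function $J$ on $(-\infty,T)\times\dO$, we let $|J|_k$ be the sum of the $L^\infty$ norms of $e^{-\Lambda t}\pa^IJ$, where $\pa^I$ runs over the products of at most $k$ of the fields $\pa_t$ and $a_i\cdot\na_x$.

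\begin{prop}\label{prop:linear}
For every $k\ge0$ there are $C_k$, $\Lambda_k$ and a function $\epsilon_k(\Lambda)$, tending to $0$ as $\Lambda\to\infty$, such that $f=\cT(S,B)$ satisfies for $\Lambda\ge\Lambda_k$
\begin{align}
\|f\|_k&\le C_k\big(\Lambda^{-1/2}\|S/\jv\|_k+\|B\|_k\big),\label{eq:lin1}\\
|j[f]|_k&\le\epsilon_k(\Lambda)\big(\|S/\jv\|_k+\|B\|_k\big).\label{eq:lin2}
\end{align}
The bound \eqref{eq:lin1} also holds for the traces of $f$. The constants do not change if $T$ is decreased.
\end{prop}

\begin{proof}
Assume first that $S$ and $B$ are smooth, with $(x,v)$-supports compact in $\Omega\times(\RR^3\setminus0)$ and in $\Sigma_-$. By the velocity lemma and \eqref{eq:tb}, the trajectories that meet these supports stay away from $\Sigma_0$ and have a bounded number of reflections, all transversal. So $f$ is smooth up to the boundary, and its support is compact and avoids $\Sigma_0$ and $\{v=0\}$.

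Let $Z^I$ be a product of $\pa_t$ and of the fields of Lemma \ref{lem:commute}. The sums $\sum_{|I|\le k}|Z^If|$ and $\sum_{|I|\le k}|Y^If|$ are pointwise comparable. On the boundary, $Z^If$ satisfies the same condition as $f$, with $Z^IB$ in place of $B$. We now replace $X$ by $\cL-\pa_t$ on the right of \eqref{eq:good}. This gives $\cL Z=(Z+\varphi)\cL-\varphi\pa_t+\jv V$ with $\varphi\in\cS$ and $V\in\cV$. By induction on $k$,
\[
|\cL Z^If|\le C\sum_{|I'|\le k}\big(|Z^{I'}S|+\jv|Z^{I'}f|\big)\le C\jv\,m\,\big(\|S/\jv\|_k+\|f\|_k\big),\qquad |I|\le k.
\]
We insert this in \eqref{eq:mild}. The speed is constant along a trajectory, and
\[
\int_0^t\jv\,m(t',v)\dd t'\le\frac{\jv\,m(t,v)}{\Lambda+\gamma\jv^2}\le\frac{m(t,v)}{2\sqrt{\gamma\Lambda}},\qquad m(t_i,v)\le e^{-\Lambda t_b}m(t,v).
\]
Since $\sum\iota(1-\iota)^{i-1}\le1$, we obtain, up to the boundary,
\[
|Y^If|\le Cm\Big(\Lambda^{-1/2}\big(\|S/\jv\|_k+\|f\|_k\big)+e^{-\Lambda t_b}\|B\|_k\Big).
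\]
For large $\Lambda$ we absorb $\|f\|_k$ and get \eqref{eq:lin1}. The flow of $H_i$ preserves $w$ and acts on $v$ by rotations, so $a_i\cdot\na_xj[f]=j[H_if]$. Then \eqref{eq:lin2} follows from the last display, \eqref{eq:tb} and dominated convergence.

For general data and $k=0$ the same computation applies directly to \eqref{eq:mild}. For $k\ge1$, let $\chi$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. We multiply $S$ by $\chi(Ny)\chi(N|v|)\chi(N/|v|)$ and $B$ by $\chi(Nw/|v|)\chi(N|v|)\chi(N/|v|)$. The derivatives $Y^I$ of these cut-offs are bounded uniformly in $N$. We then mollify, with a kernel supported in positive times. This gives data of the kind treated above, with norms at most a constant times the original ones, which converge boundedly and locally uniformly. By \eqref{eq:mild} the solutions and their traces converge, and the bounds pass to the limit.
\end{proof}

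Let $\cA$ be the set of $f\in\cS$ such that each $Y^If$ is $O(e^{-c|v|^2})$ for some $c>0$, which may depend on $I$.

\begin{cor}\label{cor:potential}
Let $\iota=0$ and $b\in\jv\cS$, and let $S\in\cA$ vanish to infinite order at $t=0$. The solution of $(\cL+b)f=S$ with specular reflection and zero initial datum belongs to $\cA$.
\end{cor}

\begin{proof}
Given $k$, choose $\vartheta_1$ and $\gamma$ such that $\|S\|_k<\infty$. By \eqref{eq:lin1}, $f\mapsto\cT(S-bf,0)$ is a contraction for $\|\cdot\|_k$ when $\Lambda$ is large. Its fixed point is the solution, since the problem is a linear differential equation along each trajectory.
\end{proof}

\section{The collision operator}\label{sec:collision}

We now show that collisions preserve conormal regularity with no loss of derivatives.

\begin{prop}\label{prop:Q}
Let $f$ and $g$ be smooth on $[0,T]\times\Omega\times(\RR^3\setminus0)$ and let $|I|\le k$. Then, almost everywhere,
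\begin{align}
|Y^IQ_+(f,g)|&\le C_k\sum_{|I'|+|I''|\le k}\iint\delta(p\cdot q)\,\langle v_*\rangle^k\,|Y^{I'}f(v')|\,|Y^{I''}g(v'_*)|\dd p\dd q,\label{eq:Qplus}\\
|Y^I\nu[f]|&\le C_k\sum_{|I'|\le k}\nu\big[|Y^{I'}f|\big],\label{eq:nu}
\end{align}
provided the right-hand sides are locally bounded. The same holds for functions on $[0,T]\times(\Sigma_+\cup\Sigma_-)$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to vertical fields.} The $v$-component of $H_i$ is an infinitesimal rotation. Hence every horizontal generator $Y$ satisfies
\[
YQ_+(f,g)=Q_+(Yf,g)+Q_+(f,Yg),\qquad Y\nu[f]=\nu[Yf].
\]
By Lemma \ref{lem:criterion}, the commutator of a horizontal and a vertical generator is an $\cS_0$-combination of vertical generators. We may therefore let the horizontal fields act first, and it suffices to treat products of vertical fields at a fixed $(t,x)$.

For $x$ near $\dO$ we write $u=u_\tau+u_nn$ for any vector $u$. For the other $x$, where $y\ge c$, we use the same notation with an arbitrary unit vector $n$. Set
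\[
b_\tau(u)=|u_\tau|+\varrho(u)+y|u|,\qquad b_n(u)=|u_n|+y|u|.
\]
If we centre the coordinates at $u$ and divide them by $b_\tau(u)$ and $b_n(u)$, the fields \eqref{eq:ver} have uniformly smooth coefficients near the origin and span $\RR^3$ uniformly. So the sum of $|Y^If(u)|$ over the vertical products of length at most $k$ is comparable to
\[
[f]_k(u):=\sum_{i+l\le k}b_\tau(u)^i\,b_n(u)^l\,|\na_\tau^i\pa_n^lf(u)|,
\]
where $\na_\tau$ and $\pa_n$ act on the velocity. We fix $v$ and distinguish two cases.

\medskip
\emph{Step 2: the case $|v_\tau|+y|v|\ge\varrho(v)/2$.} Here we move $v$ by linear maps. Call a matrix \emph{admissible} if, in the splitting $n^\perp\oplus\RR n$, its diagonal blocks are $O(1)$ and its off-diagonal blocks are $O(y)$. Products and transposes of admissible matrices are admissible. For admissible $A$, the field $Au\cdot\na_u$ is a combination of vertical generators with bounded constant coefficients.

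There is a linear map $h\mapsto A(h)$, admissible for $|h|\le1$, such that
\[
A(h)v=b_\tau(v)h_\tau+b_n(v)h_nn.
\]
Indeed, for the first term take $b_\tau h_\tau\otimes v_\tau/|v_\tau|^2$ if $|v_\tau|\ge y|v|$, and $b_\tau h_\tau\otimes v/|v|^2$ otherwise. The second term is treated in the same way. With $U=\mathrm{Id}+A(h)$, a change of variables gives
\[
Q_+(f,g)(Uv)=2(\det U)^2\iint\delta(Up\cdot Uq)\,f\big(U(v+p)\big)\,g\big(U(v+q)\big)\dd p\dd q,
\]
and $[Q_+(f,g)]_k(v)$ is controlled by the derivatives of order at most $k$ of this expression at $h=0$. With $\Phi=p\cdot q$, these are bounded combinations of terms
\begin{equation}\label{eq:terms}
\iint\Psi_1\cdots\Psi_l\ \delta^{(l)}(\Phi)\ Y^{I'}f(v+p)\ Y^{I''}g(v+q)\dd p\dd q,\qquad l+|I'|+|I''|\le k,
\end{equation}
where $\Psi_i=p\cd A_iq$ with $A_i$ admissible. We will remove the derivatives from $\delta$ by integrating by parts in $(p,q)$.

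For $\pi$ equal to one of the projections $\pi_\tau$, $\pi_n$ or to $\mathrm{Id}$, let $d_\pi(p)=\min(|\pi p|,|\pi(v+p)|)$. Put
\[
\beta_\tau=d_{\pi_\tau}+y\,d_{\mathrm{Id}},\qquad \beta_n=d_{\pi_n}+y\,d_{\mathrm{Id}},\qquad
\Theta=|p_\tau||q_\tau|+|p_n||q_n|+y|p||q|.
\]
We claim that
\begin{equation}\label{eq:key}
\beta_\tau(p)|q_\tau|+\beta_n(p)|q_n|+\beta_\tau(q)|p_\tau|+\beta_n(q)|p_n|\ \ge\ \tfrac12\big(\Theta-(1+y)\Phi\big).
\end{equation}
It suffices to add, with weights $1$, $1$ and $y$, the three inequalities
\begin{equation}\label{eq:key2}
d_\pi(p)|\pi q|+d_\pi(q)|\pi p|\ \ge\ \tfrac12\big(|\pi p||\pi q|-\pi p\cdot\pi q\big)=|\pi p||\pi q|\sin^2(\phi/2),
\end{equation}
where $\phi$ is the angle between $\pi p$ and $\pi q$. Inequality \eqref{eq:key2} is clear if $d_\pi(p)=|\pi p|$ or $d_\pi(q)=|\pi q|$. Otherwise
\[
d_\pi(p)+d_\pi(q)=|\pi(v+p)|+|\pi(v+q)|\ge|\pi p-\pi q|\ge(|\pi p|+|\pi q|)\sin(\phi/2),
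\]
and we obtain \eqref{eq:key2} on multiplying by $\min(|\pi p|,|\pi q|)$.

Each $d_\pi$ is a $1$-Lipschitz function of $\pi p$ and is at most $d_{\mathrm{Id}}$. Hence the metric $|{\rm d}p_\tau|^2/\beta_\tau^2+{\rm d}p_n^2/\beta_n^2$ is slowly varying on the set where $\beta_\tau\beta_n>0$, uniformly in $v$ and $y$. The complement of this set is negligible for the measure $\delta(\Phi)$. By \cite[Theorem 1.4.10]{Hormander}, there is a partition of unity in $(p,q)$, with bounded overlap, subordinate to boxes whose sides are a small fixed multiple of $\beta_\tau(p)$, $\beta_n(p)$, $\beta_\tau(q)$, $\beta_n(q)$. Its elements are uniformly smooth once the boxes are rescaled to unit size.

Take a box that meets $\{\Phi=0\}$, rescale it, and freeze $\Theta$ at one of its points. Then $\Phi/\Theta$ and $\Psi_i/\Theta$ are polynomials with bounded coefficients, and the gradient of $\Phi/\Theta$ is bounded below by \eqref{eq:key}. Thus there is a uniformly smooth vector field $L$ on the box with $L\Phi=\Theta$, and
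\[
\Psi_1\cdots\Psi_l\,\delta^{(l)}(\Phi)=\frac{\Psi_1}\Theta\cdots\frac{\Psi_l}\Theta\ L^l\delta(\Phi).
\]
We integrate by parts $l$ times and sum over the boxes. Since $\beta_\tau(p)\le b_\tau(v+p)$ and $\beta_n(p)\le b_n(v+p)$, the term \eqref{eq:terms} is bounded by
\[
C\sum_{i\le k}\iint\delta(\Phi)\,[f]_i(v')\,[g]_{k-i}(v'_*).
\]
The same boxes and the same argument serve for all small $h$, with $Up\cdot Uq=\Phi+O(|h|\Theta)$ in place of $\Phi$, and they give this bound with $v$ replaced by $Uv$. This justifies the differentiation under the integral.

For \eqref{eq:nu} we write $\nu[f](Uv)=2\pi\det U\int|U(v-u)|f(Uu)\dd u$, and note that the $h$-derivatives of $|U(v-u)|$ are $O(|v-u|)$.

\medskip
\emph{Step 3: the case $|v_\tau|+y|v|<\varrho(v)/2$.} Now $b_\tau(v)\approx\varrho(v)$ and $b_n(v)\approx|v_n|\approx|v|=:r$. So $[\,\cdot\,]_k(v)$ is controlled by products of $\varrho(v)\na_\tau$ and of the Euler field $v\cdot\na_v$, and we may let the latter act first. By homogeneity, the Euler field obeys the Leibniz rules of Step 1 up to a multiple of $Q_+(f,g)$ or $\nu[f]$. It remains to estimate $\varrho(v)^k\na_\tau^k$.

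Using a fixed cut-off dilated by $r$, we write $f=f_0+f_1$, with $f_0$ supported in $|u|\le r/4$ and $f_1$ in $|u|\ge r/8$, and likewise for $g$. By \eqref{eq:energy}, $Q_+(f_0,g_0)$ vanishes near $v$. The terms $Q_+(f_1,g_1)$ and $\nu[f_1]$ are estimated by translation invariance, because $\varrho(v)\le C\varrho(u)$ for $|u|\ge r/8$. In $\nu[f_0]$ we differentiate the kernel. By symmetry we are left with
\[
Q_+(f_0,g_1)(v)=2\iint\delta(\Phi)f_0(v')g_1(u)\dd v'\dd u,\qquad \Phi=(v'-v)\cdot(u-v).
\]
On the support of the integrand, $\Theta':=(v-v')\cdot v\approx r^2$. Since $u\cdot\na_u\Phi=\Phi-\Theta'$, we have
\[
\delta^{(l+1)}(\Phi)=-\frac1{\Theta'}\,(u\cdot\na_u+l+1)\,\delta^{(l)}(\Phi).
\]
Moreover $r\na_v\Phi=O(r|u|)$ and $r^2\na_v^2\Phi=O(r^2)$. Integrating by parts in $u$, we find
\[
r^k|\na_v^kQ_+(f_0,g_1)(v)|\le C\iint\delta(\Phi)\Big(\frac{|u|}r\Big)^k|f(v')|\,[g]_k(u)\dd v'\dd u.
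\]
We multiply by $(\varrho(v)/r)^k=(r/\jv)^k$. Since $|u|\le\jv\langle v_*\rangle$ by \eqref{eq:energy}, this gives \eqref{eq:Qplus}.
\end{proof}

Let $N_k(f)$ be the norm $\|f\|_k$ for $\Lambda=0$, and let $N_{-1}=0$. Proposition \ref{prop:Q}, \eqref{eq:Carleman} and \eqref{eq:energy} give the tame estimate
\begin{equation}\label{eq:tame}
\|Q(f,g)/\jv\|_k\le C_k\big(N_0(f)\|g\|_k+\|f\|_kN_0(g)+N_{k-1}(f)N_{k-1}(g)\big),
\end{equation}
where the norms are taken over $t\ge0$ and $C_k$ does not depend on $\Lambda$.

\section{Maxwell reflection in a strongly convex domain}\label{sec:maxwell}

In this section we prove Theorem \ref{thm:smooth}. We first obtain \eqref{eq:conormal}, and then deal with $v=0$, where the generators degenerate.

\subsection{Conormal regularity}

Choose $\vartheta_1$ and $\gamma>0$ with $\vartheta<\vartheta_1-\gamma T<\vartheta_1<\vartheta_0$. All the derivatives of the functions \eqref{eq:Fj} have Gaussian decay of any exponent less than $\vartheta_0$. As in Borel's lemma, let
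\[
F^a=\sum_{k\ge0}\chi(t/s_k)\frac{t^k}{k!}F_k,
\]
where $\chi\in C_c^\infty(\RR)$ equals $1$ near $0$ and $s_k\to0$ fast enough. Then $F^a$ is smooth, has the same decay and satisfies \eqref{eq:BC}. The residual $R=Q(F^a,F^a)-\cL F^a$ vanishes to infinite order at $t=0$. We extend $R$ and $h=F-F^a$ by zero to $t<0$. The pair $(h,j[h])$ is then a fixed point of the map
\[
\Gamma(g,J)=(\tilde g,j[\tilde g]),\qquad \tilde g=\cT\big(R+Q(F^a,g)+Q(g,F^a)+Q(g,g),\ MJ\big).
\]
We have $\|MJ\|_k\le C|J|_k$. By Proposition \ref{prop:linear}, we can choose constants $L_k$ so that the norms $\|(g,J)\|_k=\|g\|_k+L_k|J|_k$ have the following property: for $f=\cT(S,MJ)$ and $\Lambda\to\infty$,
\begin{equation}\label{eq:pair}
\|(f,j[f])\|_k\le\tfrac12L_k|J|_k+o(1)\,\|S/\jv\|_k.
\end{equation}

We claim that there is $\tau>0$ such that, if all the norms of $(h,j[h])$ are finite on $(-\infty,t_1]$, then they are finite on $(-\infty,t_2]$ with $t_2=\min(t_1+\tau,T)$. Since they are finite for $t_1=0$, this will prove \eqref{eq:conormal}.

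Let $\zeta(t)\in[0,1]$ be smooth, equal to $1$ for $t\le t_1-\tau$ and to $0$ for $t\ge t_1-\tau/2$. On $(-\infty,t_2]$ we define
\[
z^0=\zeta\,(h,j[h]),\qquad z^{i+1}=\Gamma z^i.
\]
By Proposition \ref{prop:linear} and \eqref{eq:tame}, every $z^i$ has finite norms of all orders. By \eqref{eq:mild}, the error $z^i-(h,j[h])$ vanishes for $t\le t_1-\tau$.

Take $k=0$ and $\Lambda=1/\tau$. On $[t_1-\tau,t_2]$, the norm $e^{\Lambda t_1}\|\cdot\|_0$ is within a factor $e$ of the one with $\Lambda=0$. In this norm the first error is bounded independently of $t_1$ and $\tau$. By \eqref{eq:tame} and \eqref{eq:pair}, an error that obeys this bound is at least halved at the next step, provided $\tau$ is small in terms of the Gaussian bounds of $F$ and $F^a$ only. Hence $z^i\to(h,j[h])$ for $\|\cdot\|_0$.

Assume now that $(z^i)$ is bounded at order $k-1$. For $\Lambda$ large, depending on $k$, the same two estimates give
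\[
\|z^{i+1}\|_k\le\tfrac12\|z^i\|_k+C.
\]
So $(z^i)$ is bounded at order $k$. By induction it is bounded at all orders, and so is its limit. This proves the claim and \eqref{eq:conormal}.

\subsection{Particles at rest}

By \eqref{eq:conormal}, $F$ is smooth for $x\in\Omega$ and $v\ne0$. We show by induction on $l$ that, for all $k$, $\na_{t,x}^k\na_v^lF$ has a Gaussian bound, locally uniformly in $x\in\Omega$. The case $l=0$ follows from \eqref{eq:conormal}. To go from $l$ to $l+1$ we use a second induction on $k$.

Let $g$ be a difference quotient in $v$, with a small step, of $\na_{t,x}^k\na_v^lF$. Fix a compact set $\Omega'\subset\Omega$ and $r>0$ with $2rT<\mathrm{dist}(\Omega',\dO)$. Let $\Omega_t=\{x:\mathrm{dist}(x,\Omega')\le r(T-t)\}$. For $x\in\Omega_0$ and $|v|\ge r$, \eqref{eq:conormal} bounds $g$ by a Gaussian, uniformly in the step. Since $Q$ commutes with translations, the induction hypotheses give
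\[
|\cL g(t,x,v)|\le C+C\sup_{|u|\le r}|g(t,x,u)|\qquad\text{for }x\in\Omega_0,\ |v|\le r.
\]
A free flight with speed at most $r$ that lies in $\Omega_t$ at time $t$ lies in $\Omega_{t'}$ at every earlier time $t'$. So Gronwall's lemma applies to the supremum of $|g(t)|$ over $\Omega_t\times\{|v|\le r\}$, and bounds it uniformly in the step. This ends the induction and the proof of Theorem \ref{thm:smooth}. \qed

\section{Specular reflection}\label{sec:specular}

From now on $\iota=0$. We write $S=Q_+(F,F)$ and $\nu=\nu[F]$, so that $(\cL+\nu)F=S$. By Theorem \ref{thm:smooth} and Proposition \ref{prop:Q}, we have $F,S\in\cA$ and $\nu\in\jv\cS$. The traces of these three functions are even in $w$. The letter $G$ stands for a function $Ce^{-c|v|^2}$ that may change from line to line, and we also use the notation $\cA$ for functions on $[0,T]\times(\Sigma_+\cup\Sigma_-)$.

The equation shows that $X_nF=S-\nu F-\pa_tF-X'F\in\cA$. By \eqref{eq:identities},
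\begin{equation}\label{eq:start}
PF\in\alpha^{-2}|v|^{-1}\cA.
\end{equation}
In particular $F$ and its tangential derivatives are continuous up to $\Sigma_\pm$. By the equation, $F$ is $C^1$ up to $\Sigma_\pm$. We will improve \eqref{eq:start} by comparing $F$ with a solution carried by the geodesics of the wall.

\subsection{Auxiliary problem on the grazing set}

On $\cU=\{\alpha<\alpha_0\}$, with $\alpha_0$ small, we use Fermi coordinates $(\bar x,y,\xi,w)$. Here $\bar x\in\dO$ is the projection of $x$, and $\xi\in T^*_{\bar x}\dO$ is the momentum conjugate to $\bar x$. We have $|\xi|\approx|v|$ on $\cU$. By Lemma \ref{lem:criterion}, $\cV_0$ is spanned there by $y\pa_y$, $w\pa_w$, $y|\xi|\pa_w$, and the fields in $(\bar x,\xi)$ that are homogeneous of degree $0$, which we call \emph{tangential}. Moreover $P'=\pa_w$ and $P-\pa_y\in\cV_0$, and Hamilton's equations give
\[
X=w\,\pa_y+(Xw)\,\pa_w+X_y,\qquad X_y-X_0\in y|v|\,\cV_0,
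\]
where $X_y$ is the geodesic field of the surface parallel to $\dO$ at distance $y$.

For $0<\sigma\le2$, we say that $\varphi\in\cA$ is \emph{$\sigma$-flat} if there is a function $\varphi_0(t,\bar x,\xi)$ such that $\varphi-\varphi_0\in\alpha^\sigma\cA$ on $\cU$. Then $\varphi_0$ is the limit of $\varphi$ at $\Sigma_0$, and its time and tangential derivatives obey the same bounds as those of $\varphi$. For $\nu$ we use the same word, with polynomial growth in $v$ instead of Gaussian decay. The next lemma holds in both settings.

\begin{lemma}\label{lem:flat}
Let $\varphi\in\cA$.
\begin{enumerate}
\item[(a)] If $|\varphi-\varphi_0|\le\alpha^\sigma G$ on $\cU$ for some $\varphi_0(t,\bar x,\xi)$, then $\varphi$ is $\sigma'$-flat for all $0<\sigma'<\sigma$.
\item[(b)] Assume that $P\varphi$ and $|v|P'\varphi$ lie in $\cA$. Assume also that the trace of $\varphi$ is even in $w$ and satisfies $|v|^2P'^2\varphi\in\cA$, in the sense of distributions on $\{v\neq0\}$. Then $\varphi$ is $2$-flat.
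\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $\varphi_0$ is the limit of $\varphi$ at $\Sigma_0$, we have $\varphi-\varphi_0\in\cA$ on $\cU$. Along an integral curve of a generator, $\alpha$ and $|v|$ change by bounded factors in unit time. Interpolating on such curves between the bound $\alpha^\sigma G$ and the bound $G$ on a high derivative gives $|Y(\varphi-\varphi_0)|\le\alpha^{\sigma'}G$ for all $\sigma'<\sigma$. We then iterate.

(b) Taylor's formula gives
\[
\varphi(y,w)-\varphi_0=y\int_0^1\pa_y\varphi(\lambda y,w)\dd\lambda+w^2\int_0^1(1-\lambda)\,\pa_w^2\varphi(0,\lambda w)\dd\lambda.
\]
The fields $\pa_t$, $y\pa_y$, $w\pa_w$ and the tangential fields commute with these dilations, so their products map $\varphi-\varphi_0$ to $O(\alpha^2G)$. In a product that contains $y|\xi|\pa_w$ we may let this field act first, and $y|\xi|\pa_w\varphi\in\alpha^2\cA$.
\end{proof}

\begin{lemma}\label{lem:aux}
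If $S$ and $\nu$ are $\sigma$-flat for some $0<\sigma\le2$, then
\begin{equation}\label{eq:normal}
DF\in\alpha^\sigma\cA,\qquad PF\in\alpha^{\sigma-2}\cA+\alpha^{\sigma-1}|v|^{-1}\cA.
\end{equation}
If moreover $\sigma\ge1$, then $P'F\in|v|^{-2}\cA$.
\end{lemma}

\begin{proof}
By \eqref{eq:Fj}, the trace of each $XF_k$ is even in $w$. So $F^a$ and $\cL F^a$ are $2$-flat by Lemma \ref{lem:flat}(b). Hence $h=F-F^a$ solves $(\cL+\nu)h=\tilde S$, where $\tilde S$ is $\sigma$-flat and vanishes to infinite order at $t=0$. Let $h_0(t,\bar x,\xi)$ solve the auxiliary problem
\[
(\pa_t+X_0+\nu_0)h_0=\tilde S_0,\qquad h_0|_{t=0}=0.
\]
The commutator of $X_0$ with a tangential field is $|\xi|$ times a tangential field. Gronwall's lemma along geodesics therefore bounds the time and tangential derivatives of $h_0$ by $e^{C\jv T}G$. Thus $h_0\in\cA$ on $\cU$.

Let $\chi=\chi(\alpha^2)$ be a cut-off supported in $\cU$ and equal to $1$ for small $\alpha$. The function $g=h-\chi h_0$ satisfies the specular condition and
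\[
(\cL+\nu)g=\tilde S-\chi\tilde S_0-\chi(\nu-\nu_0)h_0-\chi(X_y-X_0)h_0-(X\chi)h_0\ \in\ \alpha^\sigma\cA.
\]
The right-hand side vanishes to infinite order at $t=0$. Now $\alpha^{-\sigma}g$ also satisfies the specular condition, and it solves a transport equation with a source in $\cA$ and with the potential $\nu+\sigma X\alpha/\alpha$, which lies in $\jv\cS$ by \eqref{eq:symbols}. Corollary \ref{cor:potential} gives $g\in\alpha^\sigma\cA$. It follows that $Dg$ and $X_ng=(\cL-\pa_t-X')g$ lie in $\alpha^\sigma\cA$. By \eqref{eq:identities}, $g$ has the properties claimed for $F$.

Finally $F-g=F^a+\chi h_0$ satisfies $D(F-g)\in\alpha^2\cA$, $P(F-g)\in\cA$ and $|v|P'(F-g)\in\cA$.
\end{proof}

\subsection{The Lipschitz estimate}

We need two facts about averages in velocity. The second is a pointwise form of the smoothing effect of $Q_+$ discovered by Lions \cite{Lions}.

\begin{lemma}\label{lem:average}
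Fix $(t,x)$ with $x\in\bO$.
\begin{enumerate}
\item[(a)] If $|f|\le\alpha^{-\beta}|v|^{-i}G$ with $\beta\ge0$ and $i\in\{1,2\}$, and if $|g|\le G$, then
\[
\iint\delta(p\cdot q)\langle v_*\rangle^k|f(v')||g(v'_*)|\dd p\dd q\le|v|^{1-i}\,G\int_0^1\frac{\dd r}{(\sqrt y+r)^{\beta}}.
\]
\item[(b)] If $|f|\le G$, then $|\na_vQ_+(f,F)|\le G$. If $x\in\dO$ and $|f|\le\alpha^{-1/10}|v|^{-1}G$, then $|\na_vQ_+(f,F)|\le|v|^{-1}G$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:energy}, $G(v')G(v'_*)$ times any polynomial is bounded by $G(v)G(v')G(v'_*)$, with smaller exponents.

(a) After integrating in $q$, we must estimate $\int\alpha(x,u)^{-\beta}|u|^{-i}|u-v|^{-1}G(u)\dd u$. In the region where $\alpha\ge c$, this is $O(1)$ for $i=1$ and $O(1+|\log|v||)$ for $i=2$. The rest is foliated by the cones $u_n=r|u|$, $|r|\le1/2$, on which $\alpha\approx\sqrt y+|r|$. The volume element is comparable to $|u|\dd r$ times the area element of the cone. The surface integral of $|u|^{1-i}|u-v|^{-1}G(u)$ obeys the same two bounds, uniformly in $r$, and (a) follows.

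(b) At fixed $v'$ and $u=v'_*$ we have
\[
\na_v\delta(p\cdot q)=-(p+q)\,\delta'(p\cdot q),\qquad \delta'(p\cdot q)=\frac{p_\tau}{|p_\tau|^2}\cdot\na_u\,\delta(p\cdot q).
\]
We integrate by parts in $u$. By \eqref{eq:conormal}, $|\na_\tau F(u)|\le G/b_\tau(u)\le|u_\tau|^{-1/2}|u|^{-1}G$. On the plane of integration, take orthonormal coordinates $s=(s_1,s_2)$ centred at the point closest to $0$, with the first axis orthogonal to $n$. Then $|u_\tau|\ge|s_1|$ and $|u|\ge|s|$, so the integral over the plane is uniformly bounded. Hence, if $|f|\le\varphi G$,
\[
|\na_vQ_+(f,F)(v)|\le G(v)\int\frac{\varphi(v')G(v')}{|p|\,|p_\tau|}\dd v',\qquad p=v'-v.
\]
The kernel is locally integrable, which settles the case $\varphi=1$. In the second case we use $|v|\,|v'|^{-1}|p|^{-1}\le|v'|^{-1}+|p|^{-1}$. The functions $\alpha^{-1/10}$, $|v'|^{-1}+|p|^{-1}$ and $|p_\tau|^{-1}$ are locally integrable to every power less than $10$, $3$ and $2$ respectively. Since $\frac1{10}+\frac13+\frac12<1$, H\"older's inequality concludes.
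\end{proof}

\begin{prop}\label{prop:twoflat}
The functions $S$ and $\nu$ are $2$-flat. Consequently,
\begin{equation}\label{eq:final}
|DF|\le\alpha^2G,\qquad |PF|\le\Big(1+\frac\alpha{|v|}\Big)G.
\end{equation}
Moreover $|\na_{x,v}S|\le G$ and $|\na_{x,v}\nu|\le C\jv$.
\end{prop}

\begin{proof}
We have $PS=2Q_+(PF,F)$ and $P\nu=\nu[PF]$. By Lemma \ref{lem:average}(b), $|\na_vS|\le G$. Differentiating the kernel shows that $\na_v\nu$ and $\na^2_v\nu$ are bounded. We write the three steps below for $S$; they hold for $\nu$ with $C\jv$ in place of $G$.

\emph{First step.} By \eqref{eq:start} and Lemma \ref{lem:average}(a), $|PS|\le y^{-1/2}G$. So $S$ is continuous up to $\Sigma_0$, and $|S-S_0|\le(\sqrt y+|w|)G\le\alpha G$. By Lemmas \ref{lem:flat}(a) and \ref{lem:aux}, \eqref{eq:normal} holds with $\sigma=9/10$.

\emph{Second step.} Lemma \ref{lem:average}(a) now gives $|PS|\le y^{-1/20}G$. On the boundary,
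\[
|P'F|=|DF|/|w|\le\alpha^{-1/10}|v|^{-1}G,
\]
and $F$ has no jump at $w=0$ because it is even. Thus $P'S=2Q_+(P'F,F)$ on the boundary, and Lemma \ref{lem:average}(b) gives $|P'^2S|\le|v|^{-1}G$ there. Since the trace of $S$ is even,
\[
|S-S_0|\le\big(y^{19/20}+w^2/|v|\big)G\le\alpha^{19/10}G.
\]
Hence Lemma \ref{lem:aux} applies with $\sigma=3/2$.

\emph{Third step.} We now have $PF\in\alpha^{-1/2}|v|^{-1}\cA$ and $P'F\in|v|^{-2}\cA$. Proposition \ref{prop:Q} and Lemma \ref{lem:average}(a) give $PS\in\cA$ and $|v|P'S\in\cA$. On the boundary,
\[
P'F=\frac{DF}w\in\alpha^{1/2}|v|^{-1}\cA,\qquad P'^2F=\frac{D^2F-DF}{w^2}\in\alpha^{-1/2}|v|^{-2}\cA.
\]
These are distributional derivatives, since $P'F\to0$ as $w\to0$ for $v_\tau\neq0$. Therefore
\[
P'^2S=2Q_+(P'^2F,F)+2Q_+(P'F,P'F)\in|v|^{-1}\cA
\]
on the boundary. For the last term we used that $\max(|v'|,|v'_*|)\ge|v|/\sqrt2$. By Lemma \ref{lem:flat}(b), $S$ is $2$-flat, and Lemma \ref{lem:aux} gives \eqref{eq:final}.

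The gradient bounds follow from those on $PS$, $\na_vS$, $P\nu$ and $\na_v\nu$, because for any function $\varphi$
\begin{equation}\label{eq:gradx}
|\pa_{x_i}\varphi|\le|H_i\varphi|+C|P\varphi|+C|v||\na_v\varphi|.\qedhere
\end{equation}
\end{proof}

Let us compute how the normal derivative behaves at a reflection. On $\Sigma_\pm$,
\[
wP=\cL-\pa_t-\sum_i(v_\tau)_iH_i+(Kv_\tau\cdot v_\tau)P'-w\,Kv_\tau\cdot\na_v.
\]
The traces of $\cL F$, $\pa_tF$ and $H_iF$ are even in $w$. Taking odd parts, we obtain
\begin{equation}\label{eq:kick}
\frac{PF(v)+PF(\cR_xv)}2=\cB F(v),\qquad \cB:=\frac{Kv_\tau\cdot v_\tau}w\,P'-Kv_\tau\cdot\na_v.
\end{equation}
The factor $1/w$ is the source of the singular weights in earlier estimates. In our case, \eqref{eq:final} gives $|P'F/w|=|DF|/w^2\le|v|^{-2}G$, and so $|\cB F|\le G$.

\begin{proof}[Proof of Theorem \ref{thm:lip}(i)]
Between reflections, Proposition \ref{prop:twoflat} gives
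\begin{equation}\label{eq:ode}
|(\cL+\nu)\na_xF|\le G,\qquad |(\cL+\nu)\na_vF|\le|\na_xF|+G.
\end{equation}
At a reflection, $|\na_vF|$ is unchanged.

We first show that $|PF|\le G$. If $\alpha\le|v|$, this is \eqref{eq:final}. If $\alpha\ge|v|$, then $|v|\le C$, and by the velocity lemma and \eqref{eq:tb} the backward trajectory has a bounded number of reflections in $[0,T]$. By \eqref{eq:gradx} and \eqref{eq:kick}, each of them multiplies $1+|\na_{x,v}F|$ by at most a constant. So \eqref{eq:ode} gives $|PF|\le C$ in this case.

By \eqref{eq:gradx}, we now have $|\na_xF|\le G+C|v||\na_vF|$ everywhere. Hence $|\cL\na_vF|\le G+C\jv|\na_vF|$ between reflections. Gronwall's lemma along the whole trajectory yields $|\na_vF|\le e^{C\jv T}G$. This bounds $\na_{x,v}F$ by a Gaussian, and $\pa_tF$ is covered by \eqref{eq:conormal}.
\end{proof}

\subsection{Failure of \texorpdfstring{$C^1$}{C1} regularity}

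\begin{lemma}\label{lem:phi}
Let $x_0\in\dO$. There is $0\le\varphi\in C_c^\infty(\{v:w\ne0\})$, even in $w$, such that $Q_+(\cB\varphi,\varphi)(0)\ne0$.
\end{lemma}

\begin{proof}
Assume the contrary. By polarization,
\[
\iint\delta(v\cdot v')\,(\cB_v+\cB_{v'})\big[\varphi_1(v)\varphi_2(v')\big]\dd v\dd v'=0
\]
for all even test functions $\varphi_1,\varphi_2$ supported in $\{w\ne0\}$. Since tensor products span a dense set of test functions,
\[
\iint\big(\delta(v\cdot v')+\delta(v\cdot\cR_{x_0}v')\big)(\cB_v+\cB_{v'})\Psi\dd v\dd v'=0
\]
for all $\Psi\in C_c^\infty(\{w>0,\ w'>0\})$. Take $\Psi=(v\cdot v')\chi$, where $\chi\ge0$ is a small bump around a pair of orthogonal vectors. Near this pair $v\cdot\cR_{x_0}v'=v\cdot v'-2ww'\ne0$, so the integral equals $\iint\delta(v\cdot v')\,\chi\,(\cB_v+\cB_{v'})(v\cdot v')$. But
\[
(\cB_v+\cB_{v'})(v\cdot v')=ww'\,Kz\cdot z,\qquad z=\frac{v_\tau}w-\frac{v'_\tau}{w'},
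\]
which is positive because $v$ and $v'$ are not parallel. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}(ii)]
We first derive a necessary condition. Let $F$ be a solution as in part (i) that is $C^1$ up to the boundary, and let $x\in\dO$. For $v=\lambda n$, the right-hand side of \eqref{eq:kick} is zero. Letting $\lambda\to0$, we get $PF(t,x,0)=0$ for all $t$. At $v=0$ the equation reads $\pa_tF=Q(F,F)$, and therefore
\begin{equation}\label{eq:necessary}
2Q_+(PF,F)-\nu[PF]F=0\qquad\text{at }(t,x,0),\quad\text{for all }t\in[0,T],\ x\in\dO.
\end{equation}

Let $x_0$ and $\varphi$ be as in Lemma \ref{lem:phi}, and let $t_0<T/2$ be small. Choose a smooth function $\phi\ge0$ on $\RR\times\dO\times\RR^3$, even in $w$, with $\phi(t_0,x_0,\cdot)=\varphi$. We take it supported in $[t_0/2,3t_0/2]$ times a fixed compact subset of $\Sigma_+\cup\Sigma_-$. If $t_0$ is small enough, a free flight through a point of this support meets $\dO$ only once during $[0,2t_0]$, and does so transversally. We extend $\phi$ as a constant along these flights, and by zero elsewhere. This gives a smooth solution $f$ of $\cL f=0$ on $[0,2t_0]$, with specular reflection and with trace $\phi$. Its initial datum $f_{in}$ is nonnegative and lies in $C_c^\infty(\Omega\times(\RR^3\setminus0))$, so it is compatible. We continue $f$ to $[0,T]$ along the billiard flow.

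For small $\eps$, by \eqref{eq:lin1} and \eqref{eq:tame} with $k=0$, the contraction principle gives a solution of
\[
f^\eps=f+\eps\,\cT\big(Q(f^\eps,f^\eps),0\big),\qquad\text{with }\ N_0(f^\eps-f)=O(\eps).
\]
Then $F=\eps f^\eps$ is a bounded solution of \eqref{eq:B} with datum $\eps f_{in}$. By Remark \ref{rmq:uniform}, $f^\eps$ satisfies \eqref{eq:conormal} and $|Pf^\eps|\le G$ uniformly in $\eps$. So the tangential derivatives of $f^\eps$ converge to those of $f$ locally uniformly on $\Sigma_\pm$. By the equation, $Pf^\eps\to Pf$ on $\Sigma_\pm$ as well. Since $f=0$ at $v=0$, dominated convergence gives, at $(t_0,x_0,0)$,
\[
2Q_+(Pf^\eps,f^\eps)-\nu[Pf^\eps]f^\eps\ \longrightarrow\ 2Q_+(Pf,f)=2Q_+(\cB\varphi,\varphi)(0)\ne0.
\]
In the last equality we used \eqref{eq:kick} for $f$, and the fact that the odd part of $Pf$ does not contribute at $v=0$. Hence \eqref{eq:necessary} fails for small $\eps$.
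\end{proof}

\appendix

\section{Free transport in a ball}\label{app:ball}

We prove Proposition \ref{prop:ball}. Let $\Psi=\psi\circ\eta$, and let $\Delta_h^3$ be the third difference in $v$ with step $h$. Since $\sigma_p<3$, it suffices to show that on every shell $O$ and for small $h$
\begin{equation}\label{eq:besov}
\|\Delta_h^3\Psi\|_{L^p(\Omega\times O)}\le C|h|^{\sigma_p}\big|\log|h|\big|,
\end{equation}
and that the left-hand side is at least $c|h|^{\sigma_p}$ along a sequence $h\to0$ if $\psi$ is not constant on $\dO$.

As observed in \cite{Cesbron}, $\eta$ is piecewise smooth, and its gradient jumps only where $\eta\in\dO$, in the normal direction. By the Neumann condition, $\Psi$ is $C^1$ in $v$ and piecewise smooth.

\subsection{Explicit expression near the grazing set}

We rewrite the formula for $\eta$ of \cite[Appendix A]{Cesbron} so as to isolate its oscillating part. Set
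\[
r_0=\frac{x\cdot v}{|v|},\qquad \alpha=\sqrt{1-|x|^2+r_0^2},\qquad \ell=\sqrt{1-\alpha^2}.
\]
In this appendix $\alpha$ is thus half the length of a chord, and $|r_0|\le\alpha$. For $\alpha<1/2$ we identify the plane of the motion with $\mathbb C$, so that $x=\ell+ir_0$ and $v=i|v|$. Each reflection rotates the chord by $2\arcsin\alpha$. After $k$ reflections,
\[
\eta=e^{2ik\arcsin\alpha}(\ell+ir),\qquad r=r_0+|v|-2k\alpha=\alpha\,s(\theta),\qquad \theta=\frac{r_0+|v|}\alpha,
\]
where $s$ is the $2$-periodic function equal to $\theta$ on $(-1,1]$. Let $\lambda=\alpha^{-1}\arcsin\alpha$, which is a smooth function of $\alpha^2$. Then $\eta=\eta_0e^z$, where $\eta_0=e^{i\lambda(r_0+|v|)}\in\dO$ is smooth in $(x,v)$, and
\[
z=\tfrac12\log(1-\alpha^2+r^2)+i\Big(\arctan\frac r\ell-\lambda r\Big)=(\alpha^2-r^2)\Big(-\frac12+\frac{ir}3+O(\alpha^2)\Big).
\]
Indeed, $z$ is smooth in $(\alpha^2,r)$ and vanishes when $r^2=\alpha^2$. The Neumann condition removes the leading term from the Taylor expansion of $\psi$ at $\eta_0$. We are left with
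\begin{equation}\label{eq:ball}
\Psi=\psi(\eta_0)+\Psi_1,\qquad \Psi_1=\frac{\alpha^3}3(s-s^3)\,\psi'+\alpha^4W(x,v,\alpha,s),
\end{equation}
where $s=s(\theta)$, $W$ is smooth, and $\psi'=\na\psi(\eta_0)\cdot i\eta_0$ is a tangential derivative.

\subsection{Upper and lower bounds}

The set $\{\alpha\approx a\}\subset\Omega\times O$ has measure comparable to $a^3$. On it, $|\na_v^k\alpha|\le Ca^{1-k}$ and $|\na_v^k\theta|\le Ca^{-1-k}$. Hence $|\na_v^k\Psi_1|\le Ca^{3-2k}$ away from the interfaces $\{\theta\in2\mathbb Z+1\}$. Along each ray in $v$ there are $O(a^{-1})$ interfaces, and their slope is $O(a^{-1})$. So their area in $v$, integrated in $x$, is $O(a^{-2}\cdot a^3)$. It follows that $\na^3_v\Psi_1$ is a measure of mass $O(1)$ on $\{\alpha\approx a\}$.

We use these derivative bounds for dyadic $a\ge|h|^{1/2}$, and the bound $|\Psi_1|\le Ca^3$ for smaller $a$. Where $\alpha\ge1/4$ there is a bounded number of smooth interfaces. We obtain
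\[
\|\Delta_h^3\Psi\|_{L^\infty}\le C|h|^{3/2},\qquad \|\Delta_h^3\Psi\|_{L^1}\le C|h|^3\big|\log|h|\big|,
\]
and \eqref{eq:besov} follows from H\"older's inequality.

If $\psi$ is not constant on $\dO$, there is a grazing point $(x_0,v_0)$ with $v_0\in O$ near which $|\psi'|\ge c$. Consider the points of a small fixed neighbourhood of $(x_0,v_0)$ at which
\[
a\le\alpha\le2a,\qquad \alpha/2\le r_0\le\alpha,\qquad |s(\theta)|\le1/2.
\]
They form a set of measure at least $ca^3$ for small $a$. Let $h=c_1a^2x_0$, with $c_1$ small and fixed. On this set,
\[
h\cdot\na_v\theta=-\frac{r_0\,x\cdot h}{\alpha^3}+O(a)
\]
is comparable to $c_1$ in absolute value, while $(h\cdot\na_v)^2\theta=O(a)$. The three steps of $\Delta_h^3$ therefore cross no interface, and \eqref{eq:ball} gives
\[
\Delta_h^3\Psi=-2\alpha^3\psi'\,(h\cdot\na_v\theta)^3+O(a^4).
\]
Thus $\|\Delta_h^3\Psi\|_{L^p}\ge ca^{3+3/p}\geq c|h|^{\sigma_p}$, which ends the proof of Proposition \ref{prop:ball}. \qed

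\end{document}
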